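\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,framed,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\Sim}{\mathsf{Sim}_\pi}
\newcommand{\Enc}{\mathsf{Enc}}
\newcommand{\Tag}{\mathsf{tag}}

\begin{document}
\title{\textbf{Secret Potent Tree Codes}:\\
The Optimal Noise Resilience of Interactive Quantum Communication}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two parties who share neither entanglement nor randomness want to run an
interactive quantum protocol, while an adversary corrupts a fraction of
their quantum transmissions. How large can this fraction be? Brassard,
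Nayak, Tapp, Touchette and Unger (FOCS 2014) tolerated $1/6-\eps$ with
constant overhead, showed that $1/2$ is impossible, and left the true
threshold open. We determine it.
\begin{itemize}
\item For protocols with quantum inputs the threshold is exactly $1/3$.
Every protocol can be simulated at error rate $1/3-\eps$, and above $1/3$
the parties cannot even exchange two qubits.
\item For protocols with classical inputs the threshold is exactly $1/2$.
This is twice what a classical channel allows.
\end{itemize}
Both simulations have constant overhead, use systems of constant dimension,
and have exponentially small error. They are built around a potent tree
code, in the sense of Gelles and Sahai, whose short seed is kept secret.
\end{abstract}

\section{Introduction}

Schulman~\cite{Sch96} showed that a classical interactive protocol can be
protected against a constant fraction of adversarial errors at the price of
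a constant slowdown. Braverman and Rao~\cite{BR14} found the best fraction:
over a large constant alphabet, with a fixed order of speaking, it is $1/4$.

Quantum protocols are harder to protect, since a party cannot keep a copy of
what it sends. Brassard, Nayak, Tapp, Touchette and Unger~\cite{BNTTU}
gave the first simulations. If the parties start with perfect entanglement,
their simulation tolerates error rate $1/2-\eps$, which is optimal. In the
\emph{plain} model the parties start with nothing and have only the noisy
quantum channel. There the authors first distribute entanglement with a
quantum code and then simulate, which tolerates $1/6-\eps$. They observed
that approximate quantum codes of constant alphabet size would raise this to
$1/4-\eps$, the limit of their two-phase strategy. Such codes were later
constructed by Bergamaschi, Golowich and Gunn~\cite{BGG24}. The upper bound
remained $1/2$, and finding the highest tolerable error rate in the plain
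model is posed as an open problem in~\cite{BNTTU}.

We solve this problem. The model is defined in Section~\ref{sec:pre}.

\begin{theorem}[Main]\label{thm:main}
For every $\eps>0$ there is a constant $q$ such that every quantum protocol
of length $n$ has a simulation in the plain model that uses
$O(n/\eps)+O_\eps(1)$ transmissions of dimension $q$ and has error at most
$2^{-n}$ against every adversary of error rate $1/3-\eps$.
\end{theorem}

\begin{theorem}\label{thm:converse}
Consider any simulation, with $m$ transmissions of any dimension, of the
protocol that exchanges one qubit of Alice with one qubit of Bob. Some
adversary that corrupts at most $\lceil m/3\rceil$ transmissions causes
error at least $1/4$.
\end{theorem}

The attack behind Theorem~\ref{thm:converse} uses the fact that a quantum
input cannot be copied. In communication complexity the inputs are
classical, and then the answer changes.

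\begin{theorem}\label{thm:classical}
For every $\eps>0$ there is a constant $q$ such that every quantum protocol
of length $n$ with classical inputs has a simulation in the plain model that
uses $O(n/\eps)+O_\eps(1)$ transmissions of dimension $q$ and has the
following property. Against every adversary of error rate $1/2-\eps$, the
output of each party is within statistical distance $2^{-n}$ of its
noiseless distribution.
\end{theorem}

This is optimal too, because error rate $1/2$ suffices to silence the party
who speaks less. Theorem~\ref{thm:classical} applies in particular to
classical protocols, so sending them over a quantum channel doubles their
resilience. We make no claim of computational efficiency, and $q$ grows
quickly as $\eps$ shrinks.

\paragraph{Our approach.}
A quantum adversary cannot read a transmission without being charged for it.
She can, however, choose her targets adaptively and in superposition. We
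remove this freedom with a union bound: if an $N$-round simulation fails
with probability $2^{-8N}$ for every \emph{fixed} set of corrupted
positions, then it is safe against all adversaries. Once the set is fixed,
every other transmission is both intact and private.

We therefore need an interactive coding scheme whose failure exponent can be
made as large as we like, and in which a corrupted round is merely lost. For
this we use the idea of Gelles and Sahai~\cite{GS11}. A random tree code has
bad intervals, but their union is short, so they can be charged to the noise.
This can fail only with a probability whose exponent grows with the alphabet,
and an $O(N)$-bit small-bias seed is enough. A seed that short fits in the
secret key that the parties can afford to generate. We show that when the
seed is secret, the same argument also rejects the adversary's forgeries
outside a short union of intervals.

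It remains to create the key and the entanglement from nothing. Call a round
\emph{clean} if neither of its two transmissions is corrupted. At error rate
$\delta$ there are at least $(1-2\delta)N$ clean rounds. Each party
secret-shares an authentication key across all its transmissions, with
privacy threshold $\delta N$. The adversary can break one of the two keys but
not both, so we require messages to be valid under both. The keys arrive
after about $\delta N$ clean rounds, whenever these happen to occur. Clean
rounds are left over for the simulation exactly when $1-2\delta>\delta$, that
is, when $\delta<1/3$. With classical inputs the parties need not wait. They
run the protocol with every plausible partner and find out afterwards which
runs were real.

\paragraph{Other Related Work.}
Leung, Nayak, Shayeghi, Touchette, Yao and Yu~\cite{LNSTYY} study the
opposite regime, in which the noise is low and the rate approaches $1$.
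Explicit classical tree codes over a constant alphabet were found
recently~\cite{DO26,Wan26}; we do not use them.

Several of our tools come from earlier work. Teleporting the message qubit
back and forth, and undoing wrong steps in reverse order, is the method
of~\cite{BNTTU}. Franklin, Gelles, Ostrovsky and Schulman~\cite{FGOS15}
showed that a secret key turns errors into erasures and gives resilience
$1/2$. Haeupler~\cite{Hae14} used inner-product hashes with small-bias seeds
in interactive coding. Protecting quantum data with a classical key, and
carrying that key by secret sharing, is the basis of one-way approximate
quantum codes~\cite{CGS05,LS08,BGG24}. It is also related to secure message
transmission~\cite{DDWY93}. Our distillation step combines standard
techniques~\cite{BDSW96,LC99,BCGST02}.

\section{Preliminaries}\label{sec:pre}

\paragraph{Protocols.}
Alice holds a register $A$, Bob holds $B$, and a qubit $C$ travels between
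them. A protocol $\pi$ of length $n$ is a sequence of unitaries
$U^A_1,U^B_1,\dots,U^A_n,U^B_n$, where $U^A_i$ acts on $AC$ and $U^B_i$ acts
on $BC$. The input is a state $\ket\psi$ of $ABR$, where $R$ is a reference
system that nobody touches. The qubit $C$ starts in $\ket0$. After adding an
ancilla and one round, we may assume that it also ends in $\ket0$. We write
$\ket{\psi_\pi}$ for the final state of $ABR$, and we set $U^A_i=U^B_i=I$ for
$i\notin\{1,\dots,n\}$.

If the inputs are classical, each party prepares its own register from its
input and measures it at the end.

\paragraph{Simulations and adversaries.}
A simulation consists of $m$ transmissions of $q$-dimensional systems. The
number $m$ and the order of speaking are fixed in advance. The parties have
private randomness but share nothing. If $\rho$ is the final state of $ABR$,
the \emph{error} is the maximum over inputs of
$1-\bra{\psi_\pi}\rho\ket{\psi_\pi}$.

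The adversary has a memory $E$, initially $\ket0$, and applies a unitary
$V_t$ to $E$ and the $t$-th transmission. Expand
$V_t=\sum_S S\otimes V_{t,S}$, where $S$ ranges over the $q$-dimensional
Pauli operators. As in~\cite{BNTTU}, we bound her by Pauli weight.

\begin{definition}
An adversary has \textbf{error rate $\delta$} if
$V_{m,S_m}\cdots V_{1,S_1}\ket0=0$ whenever more than $\delta m$ of the $S_t$
differ from $I$. She is \textbf{static} with corrupted set $T$ if $V_t$ acts
only on $E$ for every $t\notin T$.
\end{definition}

The first condition allows adaptive choices, and superpositions of choices,
of up to $\delta m$ positions.

\begin{lemma}\label{lem:static}
Fix a simulation, an input, and a projector $\Pi$ that does not act on $E$.
Suppose the final state passes $\Pi$ with probability at most $p$ for every
static adversary with $|T|\le\delta m$. Then it passes with probability at
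most $9^mp$ for every adversary of error rate $\delta$.
\end{lemma}
\begin{proof}
Purify the operations of the parties. Put $V_t^0=I\otimes V_{t,I}$ and
$V_t^1=V_t-V_t^0$. The operator $V_t^0$ is an average of Pauli conjugates of
$V_t$, so $\|V^0_t\|\le1$ and $\|V^1_t\|\le2$. The final vector is
$\sum_Tv_T$, where $v_T$ is obtained by using $V^1_t$ for $t\in T$ and
$V^0_t$ for $t\notin T$. By definition, $v_T=0$ when $|T|>\delta m$.

Fix any other $T$. The operators $V^1_t/2$ and $V^0_t$ are contractions, so
each is one branch of a unitary that uses a fresh flag qubit. For
$t\notin T$ this unitary need not touch the transmission. Thus $2^{-|T|}v_T$
is one branch of the final state under a static adversary with set $T$, and
$\|\Pi v_T\|\le2^{|T|}\sqrt p$. Summing over $T$ gives
$\|\Pi\sum_Tv_T\|\le3^m\sqrt p$.
\end{proof}

From now on the adversary is static unless we say otherwise.

\paragraph{Parameters.}
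Let $K=\lceil13/\eps\rceil$ and $\eta=1/K$. Let $\ell$ be the least multiple
of $2K$ that is at least $2n+3$ and at least a large constant depending on
$\eps$. Put
\[
N=K\ell,\qquad \lambda=\eta\ell,\qquad n^*=n+4\ell+1 .
\]
Constants hidden in $O(\cdot)$ below may depend on $\eps$.

Our simulations have $N$ \emph{rounds}, grouped into $K$ \emph{blocks} of
$\ell$ rounds. In each round Alice transmits and then Bob transmits, so
$m=2N$. By Lemma~\ref{lem:static}, failure probability $2^{-8N}$ against
static adversaries implies failure probability $81^N2^{-8N}\le2^{-N}$ in
general. A transmission consists of a constant number of \emph{fields} of
constant size. Classical fields are measured on arrival. We write $P$ for a
party and $\bar P$ for the other one.

A round is \emph{clean} if neither of its transmissions is in $T$. A block is
\emph{good} if it has at least $\lambda$ clean rounds. The blocks that are not
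good contain fewer than $K\lambda=\ell$ clean rounds in total.

We use the following form of Schulman's interval lemma~\cite{Sch96}.

\begin{lemma}\label{lem:intervals}
The union of a finite family of integer intervals is covered by two
subfamilies, each consisting of pairwise disjoint intervals.
\end{lemma}
\begin{proof}
Take a minimal subfamily with the same union and sort it by left endpoint.
Intervals two places apart are disjoint, since otherwise the one between them
would be redundant. Split the subfamily by parity.
\end{proof}

\section{Secret Potent Tree Codes}\label{sec:potent}

\subsection{Potency Against an Offset}

Let $\Sigma=\F_2^6$ and $\Gamma=\F_2^g$, where $g=50K^2$. A \emph{linear tree
code} $H$ is a sequence of matrices $H_t\in\F_2^{g\times6t}$, $1\le t\le N$.
The arc that enters the node $x\in\Sigma^t$ has label $H_tx$.

\begin{definition}
Let $e\in\Gamma^N$. An interval $[s,t]$ is \textbf{$e$-bad} if there is a
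string $z\in\Sigma^t$, whose first nonzero symbol is at position $s$, such
that $H_jz_{\le j}=e_j$ for at least $\eta(t-s+1)$ indices $j\in[s,t]$. The
code is \textbf{$e$-potent} if the union of its $e$-bad intervals has at most
$\ell$ points.
\end{definition}

For $e=0$ this is the potency of~\cite{GS11}, specialized to linear codes.
Below, $e$ will be the offset that the adversary adds to the labels.

A distribution on bit strings is $\beta$-biased if every nonempty parity has
bias at most $\beta$. By Fourier expansion, any $k$ independent linear
equations then hold with probability at most $2^{-k}+\beta$. A
$\beta$-biased string of length $M$ can be generated from $O(\log(M/\beta))$
uniform bits~\cite{AGHP92}. We take all entries of $H$ from a
$2^{-25N}$-biased string, so the seed has $O(N)$ bits.

\begin{proposition}\label{prop:potent}
For every fixed $e$, the code $H$ is $e$-potent except with probability
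$2^{-15N}$.
\end{proposition}
\begin{proof}
If it is not, Lemma~\ref{lem:intervals} gives disjoint $e$-bad intervals of
total length more than $\ell/2$. Record their endpoints, the symbols of their
strings $z$ inside them, and the set $J$ of indices at which
$H_jz_{\le j}=e_j$. There are at most $4^N2^{6N}2^N=2^{9N}$ such witnesses.

Each witness imposes $g|J|\ge g\eta\ell/2=25N$ linear equations on $H$. They
are independent, because each involves a different row and every $z_{\le j}$
is nonzero. So a witness holds with probability at most $2\cdot2^{-25N}$, and
a union bound finishes the proof.
\end{proof}

\subsection{Decoding}

Suppose the sender follows a path $x\in\Sigma^N$ and the receiver obtains
$y_t=H_tx_{\le t}+e_t$. Call $x'\in\Sigma^t$ \emph{plausible} if, for every
$s\le t$, we have $H_jx'_{\le j}=y_j$ for at least $\eta(t-s+1)$ indices
$j\in[s,t]$. At time $t$ the decoder outputs the plausible string if there is
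exactly one. Otherwise it outputs nothing.

\begin{lemma}\label{lem:decode}
If $H$ is $e$-potent, then for every $x$:
\begin{enumerate}
\item[(i)] the decoder outputs a wrong string at no more than $\ell$ times;
\item[(ii)] it outputs $x_{\le t}$ at all but $3\ell$ of the times $t$ with
$e_t=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose $x'\ne x_{\le t}$ is plausible and first differs from $x$ at position
$s$. Then $z=x'-x_{\le t}$ shows that $[s,t]$ is $e$-bad. So a wrong
plausible string exists at no more than $\ell$ times, which gives~(i).

If $x_{\le t}$ is not plausible, then $t$ lies in an interval in which less
than an $\eta$ fraction of the $e_j$ vanish. By Lemma~\ref{lem:intervals}, the
union of all such intervals contains at most $2\eta N=2\ell$ indices with
$e_j=0$. Adding the $\ell$ times above gives~(ii).
\end{proof}

\subsection{Simulating $\pi$ with a Late Start}

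Suppose for now that the parties share $2N$ EPR pairs and a secret key. The
key consists of the seed of $H$ and uniform pads $p^A_t,p^B_t\in\Gamma$. Later
the two parties will gain access to these resources at different times, so we
let each of them \emph{sleep} for an initial period.

In each round Alice takes a \emph{turn} and then Bob does. Every turn ends by
teleporting $C$ to the other party over a fresh pair. No correction is
applied, so the teleportation acts on $C$ as a Pauli operator, given by the
outcome of the Bell measurement. We ignore global phases.

Each party $P$ has a counter $\kappa$, initially $0$. Before teleporting, it
either stays idle or makes a \emph{move}. In a move it applies a Pauli $Q$ to
$C$ and then does one of two things:
\begin{itemize}
\item \emph{forward}: apply $U^P_{\kappa+1}$ and increase $\kappa$ by one;
\item \emph{backward}: apply $(U^P_\kappa)^{-1}$ and decrease $\kappa$ by one.
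\end{itemize}
The type of the turn, the Pauli $Q$ and the Bell outcome form one symbol of
$\Sigma$. Unused type codes are read as idle. The sequence of these symbols is
the party's \emph{history}.

The two histories determine a \emph{stack} and a Pauli \emph{frame} $F$.
Initially the stack is empty and $F=I$. A teleportation multiplies $F$ by its
outcome. A move with Pauli $Q$ has the following effect.
\begin{itemize}
\item If $QF=I$ and the top entry has the same party and the opposite
direction, that entry is popped and $F$ becomes the Pauli stored in it.
\item Otherwise the entry (party, direction, $QF$) is pushed and $F$
becomes $I$.
\end{itemize}
By induction, the counter of a party equals the number of its forward entries
minus the number of its backward entries. Hence a pop applies the inverse of
the unitary of the popped entry. So if the entries have unitaries
$W_1,\dots,W_k$ and Paulis $S_1,\dots,S_k$, the joint state is
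\begin{equation}\label{eq:state}
F\,(W_kS_k)\cdots(W_1S_1)\ket\psi\ket0 .
\end{equation}

The \emph{prefix} is the longest initial part of the stack that consists of
forward entries with Pauli $I$ and alternates Alice, Bob, Alice, and so on.
The remaining entries are \emph{junk}. The \emph{due move} has $Q=F$. If there
is junk, the due move pops the top entry. Otherwise it extends the prefix. In
either case it belongs to one specific party, and idle turns do not change
which one. The simulation is given in Figure~\ref{fig:sim}.

\begin{figure}[htb]
\begin{framed}\small
Turn of party $P$ in round $t$:
\begin{enumerate}
\item If asleep, send the label $0$, store incoming labels, and postpone the
turn. On waking, first carry out all postponed turns as idle turns, without
sending their labels.
\item Subtract the pads from the labels received so far and run the decoder
on them.
\item If it outputs a string, treat that string as the history of $\bar P$ and
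compute the stack and the frame. If the due move belongs to $P$, make it. In
all other cases stay idle.
\item Teleport $C$, extend the own history $x$, and send $H_tx_{\le t}+p^P_t$.
\end{enumerate}
\end{framed}
\caption{The simulation $\Sim$}\label{fig:sim}
\end{figure}

\begin{proposition}\label{prop:sim}
Let an environment, independent of the shared resources, read and replace the
labels in $T$ and choose when each party wakes. Suppose both parties wake by
the end. Except with probability $2^{-14N}$:
\begin{enumerate}
\item[(i)] if either counter ends at $n^*$ or above, then $ABR$ ends in the
state $\ket{\psi_\pi}$;
\item[(ii)] if both parties are awake during at least $21\ell$ clean rounds,
then both counters end at $n^*$ or above.
\end{enumerate}
\end{proposition}
\begin{proof}
A postponed turn is a measurement of the sleeper's own qubits, and it commutes
with everything that the others do. We may therefore assume that it is made on
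time, and that only its label is replaced by $0$.

Every padded label $c_t=H_tx_{\le t}+p_t$, whether it is sent or not, is
uniform given all that came before. So we may sample the $c_t$ first and
define the pads from them. The environment sees nothing else. Hence the
offsets $e_t=(\text{received label})-c_t$ in the two directions are
independent of $H$. By Proposition~\ref{prop:potent} we may assume that $H$ is
potent against both. Lemma~\ref{lem:decode} holds for all paths at once, so it
does not matter that the histories depend on $H$.

Let $\Phi$ be the length of the prefix minus the number of junk entries. A due
move increases $\Phi$ by one and creates no junk. Any other move decreases
$\Phi$ by at most one and creates at most one junk entry. Such a move requires
a wrong decoding, so there are at most $2\ell$ of them. In particular, the
final stack has at most $2\ell$ junk entries.

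(i) If a counter is at least $n+4\ell+1$, that party has at least $n+2\ell+1$
entries in the prefix. The other party then has at least $n+2\ell$. The junk
entries move each counter by at most $2\ell$, so all their unitaries have index
greater than $n$ and equal $I$. By~\eqref{eq:state}, the state is
$\ket{\psi_\pi}\ket0$ up to a Pauli on $C$.

(ii) In a clean round $t$ in which both parties are awake, both offsets vanish.
By Lemma~\ref{lem:decode}, for all but $6\ell+1$ of these rounds, Bob in round
$t$ and Alice in round $t+1$ both decode correctly. These two turns are
consecutive, so at least one of them makes a due move. Thus finally
\[
\Phi\ge21\ell-(6\ell+1)-2\ell\ge2n+12\ell+2 .
\]
Each party has at least $n+6\ell+1$ entries in the prefix, so its counter is at
least $n+4\ell+1$.
\end{proof}

\section{Starting from Nothing}\label{sec:setup}

\subsection{Authentication with Two Keys}\label{sec:auth}

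At the start of block $b$, party $P$ fixes a \emph{record} $v_{P,b}$ of $O(N)$
bits that it wants $\bar P$ to learn. Records need not be secret. We view them
as elements of a field $\F$ of size $2^{wN}$, where $w\ge11$ is an integer
constant.

A \emph{key} $\mu$ consists of a pair $(\alpha_{P,b},\beta_{P,b})\in\F^2$ for
each party and block. It defines the one-time tags~\cite{WC81}
\[
\Tag_\mu(P,b,v)=\alpha_{P,b}\,v+\beta_{P,b}.
\]
The tag is additive in $\mu$. We identify keys, $\F_2$-linearly, with vectors
in $\F_{q_0}^\ell$, where $q_0=2^{4K^2w}$.

\begin{lemma}\label{lem:codes}
Let $L=q_0^{4K}$.
\begin{enumerate}
\item[(a)] For each level $i\in\{0,\dots,K\}$ there is a linear map
$\Enc_i:\F_{q_0}^\ell\times\F_{q_0}^{(i+1)\ell}\to\F_{q_0}^N$ with two
properties. For every $\mu$ and uniform $\nu$, any $i\ell$ coordinates of
$\Enc_i(\mu,\nu)$ are uniform. For every word, at most $L$ pairs $(\mu,\nu)$
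have an encoding that agrees with it in $(i+3)\ell$ or more positions.
\item[(b)] Strings of $O(N)$ bits can be encoded by $\ell$ symbols of a
constant alphabet, so that fewer than $2K$ codewords agree with any given word
in $\lambda$ or more positions.
\end{enumerate}
\end{lemma}
\noindent The proof is in Appendix~\ref{app:codes}. Each party $P$ acts as
follows.
\begin{enumerate}
\item For each level $i$, it picks a uniform key $\mu^i_P$ and a uniform
$\nu$. In round $t$ it sends coordinate $t$ of $\Enc_i(\mu^i_P,\nu)$.
\item At the start of each block it forms its \emph{level-$i$ list}. This is
the set of keys that have an encoding agreeing, in at least $(i+3)\ell$
positions, with the level-$i$ coordinates received in earlier blocks.
\item During block $b$ it sends a \emph{packet}, encoded with the code of
Lemma~\ref{lem:codes}(b). The packet holds $v_{P,b}$ and the sorted set of its
tags under all of $P$'s own keys and all keys in $P$'s lists. It has $O(N)$
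bits.
\item At the end of the block, its \emph{candidates} are the packets whose
codewords agree with the received word in at least $\lambda$ positions. The
record of a candidate is \emph{$(i,j)$-verified} if the candidate contains its
tag under $\mu^i_P$, and also its tag under some key in $P$'s level-$j$ list.
\end{enumerate}
The keys and lists are used for nothing else. Let $u_P(b)$ be the number of
corrupted transmissions of $P$ in the first $b$ blocks.

\begin{lemma}\label{lem:auth}
\begin{enumerate}
\item[(i)] Suppose that before block $b$ there were at least $(i+3)\ell$
uncorrupted transmissions of $P$ and at least $(j+3)\ell$ of $\bar P$. Suppose
also that block $b$ has at least $\lambda$ uncorrupted transmissions of
$\bar P$. Then $P$ $(i,j)$-verifies $v_{\bar P,b}$.
\item[(ii)] Except with probability $2^{-10N}$, the following holds for all
$P,b,i,j$ with $u_P(b)\le i\ell$ or $u_{\bar P}(b)\le j\ell$. The only record
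that $P$ can $(i,j)$-verify in block $b$ is $v_{\bar P,b}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The key $\mu_P^i$ is in the list of $\bar P$, the key $\mu^j_{\bar P}$ is in
the list of $P$, and the true packet is a candidate.

(ii) Fix a key $\mu=\mu_P^i$, and let $b$ be the last block with
$u_P(b)\le i\ell$. A \emph{test} is a comparison, made in one of the first $b$
blocks, between a received tag and the tag of a false record under $\mu$ or
under a key in the level-$i$ list of $\bar P$. A violation of~(ii) requires a
successful test for one of the $2(K+1)$ keys. There are only $O(1)$ tests.

Consider the modified execution in which every test for $\mu$ is declared a
failure. It agrees with the real one until the first successful test. We claim
that its first $b$ blocks can be generated without knowing the slopes $\alpha$
of $\mu$.

The coordinates of $\Enc_i(\mu,\nu)$ that the adversary sees are uniform and
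independent of $\mu$. Together with what she delivers, they determine the
difference between the received word and the sent word. By linearity, each
level-$i$ list of $\bar P$ has the form $\mu+D$, where the set $D$ depends only
on this difference. Next, for each sender $P'$ and block $b'$, the value
$\tau=\Tag_\mu(P',b',v_{P',b'})$ is uniform and independent of the slopes,
because $\beta_{P',b'}$ is used only here. The tag of the true record under
$\mu+\Delta$ is $\tau+\Tag_\Delta(P',b',v_{P',b'})$. So the tags that are sent
or checked for true records are functions of the values $\tau$ and the sets
$D$. This proves the claim.

The tag of a false record $v$ under $\mu+\Delta$ equals
\[
\tau+\alpha_{P',b'}\,(v-v_{P',b'})+\Tag_\Delta(P',b',v),
\]
which by the claim is uniform given the modified execution. Each test therefore
succeeds with probability $2^{-wN}$, and a union bound gives~(ii).
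\end{proof}

\subsection{Distilling the Resources}

A \emph{raw field} carries halves of $2r$ fresh EPR pairs, where $r$ is a
constant. The sender keeps the other halves.

\begin{lemma}\label{lem:distill}
For a large enough $r$ there is a procedure with the following properties. It
starts after at most $2N$ raw fields have been sent, in either direction. It
consists of a public $O(N)$-bit \textbf{challenge} from Alice, followed by a
public $O(N)$-bit \textbf{reply} from Bob, which may be ``abort''. If both are
delivered unchanged, then:
\begin{enumerate}
\item[(i)] Bob does not abort if at least $\lambda$ raw fields are uncorrupted.
\item[(ii)] The resulting state is within trace distance $2^{-10N}$ of one in
which, unless Bob aborted, the parties hold the EPR pairs and the key required
by $\Sim$, in tensor product with everything else.
\end{enumerate}
Bob has his share once he has processed the challenge, and Alice has hers once
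she has processed the reply.
\end{lemma}
\noindent The proof is in Appendix~\ref{app:distill}.

Each party's steps in this procedure act only on its own stored qubits, which
are otherwise left alone. So if the two messages are delivered unchanged but
late, we may pretend that all steps were performed as soon as the challenge was
chosen. The delays then only determine when each party wakes up in $\Sim$.

\section{Applications -- Protocols with Quantum Inputs}

\subsection{Simulation at Error Rate $1/3-\eps$}

Let $\delta=1/3-\eps$ and $h=\lceil\delta K\rceil$. The parties run the
following components side by side, in separate fields.
\begin{enumerate}
\item In the first $h+1$ blocks, every transmission carries a raw field. Alice
then prepares her challenge, which is her record in all later blocks.
\item The authentication of Section~\ref{sec:auth} runs throughout. A party
\emph{accepts} a record if it is $(h,h)$-verified. Records are empty until a
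party has something to say.
\item When Bob first accepts a challenge, he processes it and wakes up. His
reply is his record from then on. When Alice first accepts a reply, she
processes it and wakes up.
\item The simulation $\Sim$ runs throughout, with these waking times.
\end{enumerate}
The constants are chosen in the order $K,g,r,w,L$ and finally the packet
alphabet. Each depends only on the earlier ones, so the dimension $q$ depends
only on $\eps$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a static adversary with $|T|\le2\delta N\le2h\ell$. One of the two parties
has at most $h\ell$ corrupted transmissions, so Lemma~\ref{lem:auth}(ii) applies
to every $(h,h)$-verification. At a cost of $2^{-10N}$, we pass to the execution
in which false records are always rejected.

We first bound the waking times. The number of clean rounds is at least
$(1-2\delta)N=\delta N+3\eps N$. Let $b_0$ be the first block by whose end there
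have been $(h+3)\ell$ clean rounds. Then $b_0\ge h+3$, so the challenge has been
prepared. By Lemma~\ref{lem:auth}(i), in every later good block each party
accepts the record of the other. Hence Bob is awake after the first good block
that follows $b_0$, and Alice is awake after the second.

Up to that point there are at most $(h+4)\ell$ clean rounds in the first $b_0$
blocks, at most $2\ell$ in the two good blocks, and fewer than $\ell$ elsewhere.
The total is at most $(h+7)\ell\le\delta N+8\ell$. So these blocks exist, and
both parties are awake during at least $3\eps N-8\ell\ge21\ell$ clean rounds.

Of the $2(h+1)\ell$ raw fields, at least $2\ell\ge\lambda$ are uncorrupted. By
Lemma~\ref{lem:distill}, Bob does not abort, and at a further cost of $2^{-10N}$
we may assume that the resources are perfect. The authentication layer depends
only on the public records. So this layer and the adversary together form an
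environment as in Proposition~\ref{prop:sim}. By that proposition, the final
state is $\ket{\psi_\pi}$ except with probability $2^{-14N}$.

The error against static adversaries is thus at most $2^{-8N}$. Apply
Lemma~\ref{lem:static} with $\Pi=I-\ket{\psi_\pi}\bra{\psi_\pi}$. The error
against all adversaries is at most $2^{-N}\le2^{-n}$.
\end{proof}

\subsection{The Matching Upper Bound}

The idea is that during the first third of the simulation, Alice may be talking
to an impostor, so she must hold on to her qubit. After that, the adversary can
afford to silence her.

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
Let $k=\lceil m/3\rceil$. After the first $k$ transmissions, one of the parties
makes at most $k$ more. By symmetry, assume it is Alice. Let her input qubit be
maximally entangled with $R$, and let Bob's be $\ket0$. For a qubit $O$, let
$\Pi_O$ project $RO$ onto that maximally entangled state. Suppose the error is at
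most $\theta$ against both of the following adversaries.

The first adversary leaves the first $k$ transmissions alone and replaces all of
Alice's later ones by $\ket0$. Bob's output qubit is then obtained by applying a
fixed channel $\Lambda$ to what he holds at time $k$. It passes the test with
probability at least $1-\theta$.

The second adversary corrupts exactly the first $k$ transmissions. She runs her
own copy of Bob, with input $\ket0$, in conversation with Alice. She discards the
real Bob's messages and sends him $\ket0$ each time. At time $k$, the joint state
of $R$ and her copy equals the joint state of $R$ and Bob in a noiseless run. She
applies $\Lambda$ to her copy and obtains a qubit $O'$ that passes $\Pi_{O'}$ with
probability at least $1-\theta$. In this same execution, the real Bob's output
$O$ passes $\Pi_O$ with probability at least $1-\theta$.

Since $\|\Pi_O\Pi_{O'}\|=1/2$, we have $\|\Pi_O+\Pi_{O'}\|\le3/2$. Hence
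$2(1-\theta)\le3/2$, that is, $\theta\ge1/4$.
\end{proof}

\section{Applications -- Protocols with Classical Inputs}

At error rate $1/2-\eps$ there may be only $2\eps N$ clean rounds, too few to
authenticate before simulating. Instead, the parties run many \emph{sessions} in
parallel, one for each guess of where the true messages are. Every session has its
own fields, its own resources and its own copy of the initial state.

A session is a tuple $\sigma=(b,b',k,k')$ with $2\le b<b'\le K$ and
$1\le k,k'<2K$. It proceeds as follows.
\begin{enumerate}
\item All transmissions before block $b$ carry raw fields for $\sigma$. Alice then
prepares a challenge.
\item At the end of block $b$, Bob adopts the challenge for $\sigma$ that appears in
his $k$-th candidate, in lexicographic order. He processes it, prepares a reply, and
wakes up.
\item At the end of block $b'$, Alice adopts the reply for $\sigma$ that appears in
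her $k'$-th candidate. She processes it and wakes up.
\item The simulation $\Sim$ runs throughout, with these waking times.
\end{enumerate}
A party drops the session if the message it needs is missing or the reply is
``abort''. A party's record lists, for all sessions, the challenges and replies that
it has prepared or adopted so far. The number of sessions depends only on $K$, so
records have $O(N)$ bits and $q$ is again a constant.

The authentication of Section~\ref{sec:auth} runs throughout, but it is consulted only
at the end. A party \emph{accepts} a record in block $b$ if the record is
$(i,j)$-verified for some levels with $i+j\ge b$. It takes a record from the
\emph{last} block in which it accepted one. It then selects the first session that it
has not dropped, whose challenge and reply both appear in that record exactly as in
its own, and in which its own counter is at least $n^*$. It measures its register in
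that session to get its output.

The adversary can forge records in early blocks. The next lemma shows that she cannot
have the last word.

\begin{lemma}\label{lem:last}
Let $|T|\le(1-2\eps)N$, and let $b^*$ be the last block that has at least $\lambda$
uncorrupted transmissions of $\bar P$. Outside the failure event of
Lemma~\ref{lem:auth}(ii), the record taken by $P$ is $v_{\bar P,b}$ for some
$b\ge b^*$.
\end{lemma}
\begin{proof}
There are at least $2\eps N\ge26\ell$ clean rounds, so $b^*$ exists. Let $b\ge b^*$.
After block $b$, all but at most $\ell$ of the $(K-b)\ell$ transmissions of $\bar P$
are corrupted. Therefore
\begin{equation}\label{eq:budget}
u_P(b)+u_{\bar P}(b)\le(K-26)\ell-(K-b-1)\ell=(b-25)\ell .
\end{equation}
If $i+j\ge b$, it follows that $u_P(b)\le i\ell$ or $u_{\bar P}(b)\le j\ell$. By
Lemma~\ref{lem:auth}(ii), every record accepted in block $b^*$ or later is true.

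It remains to show that $P$ accepts in block $b^*$. Let $d_P$ and $d_{\bar P}$ be the
numbers of uncorrupted transmissions of the two parties before that block.
By~\eqref{eq:budget},
\[
d_P+d_{\bar P}\ge2(b^*-1)\ell-(b^*-25)\ell=(b^*+23)\ell .
\]
Each of the two numbers is at most $(b^*-1)\ell$, so each is at least $24\ell$. Then
$i=\lfloor d_P/\ell\rfloor-3$ and $j=\lfloor d_{\bar P}/\ell\rfloor-3$ are valid levels,
and $i+j\ge b^*$. Now apply Lemma~\ref{lem:auth}(i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classical}]
Fix a static adversary with $|T|\le(1-2\eps)N$. There are at least $26\ell$ clean
rounds, and at most $4\ell$ of them occur by the end of the third good block. So at
least $22\ell$ occur later, and there is a fourth good block. Let $b_2$ and $b_3$ be
the second and third good blocks.

Call a session \emph{faithful} if each party adopted the message that the other
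prepared for it. Fix a session $\sigma$, and consider the modified execution in which
its two messages are always adopted correctly. On the event that $\sigma$ is faithful,
the real and modified executions coincide. In the modified execution, the adversary,
the authentication layer and the other sessions together form an environment for
$\sigma$. So Lemma~\ref{lem:distill} and Proposition~\ref{prop:sim} apply to it. It
follows that in the real execution each of the following events has probability at most
$2\cdot2^{-10N}$.
\begin{enumerate}
\item[(a)] The session is faithful and not dropped, one of its counters ends at $n^*$ or
above, and its registers fail the test for $\ket{\psi_\pi}$.
\item[(b)] The session is faithful and has $(b,b')=(b_2,b_3)$, but it is dropped or one
of its counters ends below $n^*$.
\end{enumerate}
For (b) we used that the first good block supplies $\lambda$ uncorrupted raw fields, and
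that at least $21\ell$ clean rounds follow block $b_3$.

In blocks $b_2$ and $b_3$ the true packets are candidates. So for some $k,k'$ the session
$(b_2,b_3,k,k')$ is faithful. Its challenge and reply appear in both parties' records in
every block after $b_3$. Since there is a fourth good block, $b^*>b_3$ for both parties.
Thus, outside the events (b) and the failure event of Lemma~\ref{lem:auth}(ii),
Lemma~\ref{lem:last} shows that each party has a session to select. Moreover, the record
it uses is true and entries of a record never change, so the selected session is
faithful.

Fix a party. Let $\Pi$ be the projector onto the event that it selects no session, or
that the registers of the selected session are orthogonal to $\ket{\psi_\pi}$ just
before the final measurements. A union bound over the $O(1)$ sessions shows that $\Pi$
has probability at most $2^{-8N}$. By Lemma~\ref{lem:static}, it has probability at most
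$2^{-N}$ against every adversary of error rate $1/2-\eps$. The state is therefore within
trace distance $2^{-N/2}\le2^{-n}$ of one in which the selected registers hold exactly
$\ket{\psi_\pi}$. In that state the party's output has its noiseless distribution.
\end{proof}

\appendix
\section*{Appendix}

\section{Details of Lemma~\ref{lem:codes}}\label{app:codes}

(a) Choose $\Enc_i(\mu,\nu)=G\mu+G'\nu$ with uniformly random matrices $G$ and $G'$. Note
that $q_0\ge2^{2K}$. A fixed set of $i\ell$ rows of $G'$ is linearly dependent with
probability at most $q_0^{-\ell}\le2^{-2N}$. So, except with probability $2^{-N}$, all such
sets are independent. This gives the first property.

For the second we use the argument of Zyablov and Pinsker~\cite{ZP81}. More than
$L=q_0^{4K}$ pairs $(\mu,\nu)$ must include $4K$ linearly independent ones, and the
encodings of these are independent and uniform. Take a union bound over the word, the $4K$
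pairs and their agreement sets. The probability of a violation is at most
\[
q_0^N\Big(q_0^{(i+2)\ell}\,2^N\,q_0^{-(i+3)\ell}\Big)^{4K}
=q_0^{-3N}\,2^{4KN}\le2^{-2KN}.
\]
Hence some choice of $G,G'$ has both properties.

(b) Over an alphabet of size $q_1$, a greedy choice gives at least
$q_1^{\eta^2\ell/2}/2^\ell$ words of length $\ell$, any two of which agree in at most
$\eta^2\ell/2$ positions. For a large constant $q_1$ this is enough to encode $O(N)$ bits.
Suppose $2K$ codewords each agree with one word in $\eta\ell$ positions. By
inclusion--exclusion, their agreement sets cover at least
$2\ell-\binom{2K}{2}\eta^2\ell/2>\ell$ positions, which is impossible. \qed

\section{Details of Lemma~\ref{lem:distill}}\label{app:distill}

We use the quantum Gilbert--Varshamov bound~\cite{CRSS97}: for all large even $\lambda$,
there is a stabilizer code that encodes $\lambda/2$ qubits into $\lambda$ qubits and corrects
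any error on at most $\lambda/50$ of them. Let $W$ be a Clifford unitary that maps its
stabilizer generators to the $Z$ operators of the last $\lambda/2$ qubits. A bar denotes
complex conjugation.

\paragraph{The procedure.}
\begin{enumerate}
\item For each raw field, Alice picks an independent uniform Clifford unitary $G$ on $2r$
qubits. She applies it to her halves and measures the last $r$ of them in the standard basis.
The challenge lists these unitaries and outcomes.
\item For each raw field, Bob applies $\bar G$ to his halves and measures the last $r$. The
field \emph{survives} if his outcome equals Alice's. If fewer than $\lambda$ fields survive,
he aborts.
\item Otherwise, the unmeasured pairs of the first $\lambda$ survivors are arranged in $r$
groups, each with one pair from every one of these survivors. In each group Bob applies
$\bar W$ and measures the last $\lambda/2$ qubits. The reply lists the survivors and these
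outcomes.
\item In each group Alice applies $W$ and measures the last $\lambda/2$ qubits. She treats the
XOR of her outcome and Bob's as a syndrome, and finds an error $S$ of minimum weight with that
syndrome. To her first $\lambda/2$ qubits she applies the corresponding part of $WSW^\dagger$.
\end{enumerate}
This leaves $r\lambda/2=rN/(2K^2)$ pairs. The parties keep $2N$ of them and measure the others
in the standard basis to get the key. We take $r\ge1100K^2$, and large enough for the key to
contain the seed and the pads.

\paragraph{Analysis.}
An uncorrupted field always survives, which proves~(i).

For~(ii), we bound the probability that Bob does not abort and the $r\lambda/2$ output pairs
fail the test for being perfect EPR pairs. As in~\cite{LC99}, this probability does not change
if all raw pairs are measured in the Bell basis just before Step~1. Indeed, the unitaries
$G\otimes\bar G$ and $W\otimes\bar W$ and the Pauli corrections permute Bell states. The
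measured pairs are discarded, and only the XOR of their two outcomes is used, which is a
Bell-diagonal observable. The final test is Bell-diagonal as well.

So we may assume that each raw field carries a definite Pauli error $S$, fixed before the
unitaries $G$ are chosen. Step~1 and Step~2 turn it into $GSG^\dagger$. If $S\ne I$, this is a
uniform non-identity Pauli. The field survives only if its $X$ part vanishes on the last $r$
qubits, which has probability $(2^{3r}-1)/(2^{4r}-1)\le2^{-r}$. These events are independent
for different fields. Hence the probability that more than $\lambda/50$ erroneous fields survive
is at most
\[
2^{2N}\,2^{-r\lambda/50}\le2^{-20N}.
\]
Outside this event, each group has an error of weight at most $\lambda/50$, and Step~4 corrects
it.

Thus the projector onto ``Bob aborts, or the output pairs are perfect'' has probability at least
$1-2^{-20N}$. Projecting onto it moves the state by at most $2^{-10N}$ in trace distance. In the
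projected state, unless Bob aborted, the output pairs are in a pure state, and therefore in
tensor product with everything else. The same then holds for the key obtained by measuring them.
\qed

\end{document}
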